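\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hit}{\mathsf{Hit}}
\newcommand{\e}{\varepsilon}
\newcommand{\sub}{\subseteq}

\begin{document}

\title{The hereditarily indecomposable images of the pseudo-arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A continuum is \emph{weakly chainable} if it is a continuous image of the pseudo-arc. We prove that the pseudo-arc is the only nondegenerate continuum that is both weakly chainable and hereditarily indecomposable.

This answers a question recorded by Hoehn and Oversteegen, who reached the same conclusion from the stronger hypothesis of span zero. The proof rests on an approximation theorem: if $X$ is a nondegenerate, hereditarily indecomposable, tree-like continuum, then every subcontinuum of $X \times \R^n$ that projects onto $X$ is a Hausdorff limit of graphs of continuous functions.

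It follows that every such $X$ is co-existentially closed. We also show that the theory of continua has a model companion. Hence for every such $X$, the algebra $C(X)$ has the same first-order theory as the algebra of continuous functions on the pseudo-arc.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{continuum} is a nonempty, compact, connected, metrizable space. It is \emph{chainable} if, for every $\e > 0$, it admits a map to $\R$ whose fibers have diameter less than $\e$. (Maps are always continuous.) It is \emph{hereditarily indecomposable} if any two of its subcontinua are disjoint or nested. Bing \cite{Bing} proved that, up to homeomorphism, exactly one nondegenerate continuum has both properties. This is the \emph{pseudo-arc}.

A continuum is \emph{weakly chainable} if it is a continuous image of a chainable continuum or, equivalently, of the pseudo-arc. This class was characterized by Lelek \cite{Lelek62} and Fearnley \cite{Fearnley}. It is much larger than the class of chainable continua, since it contains every locally connected continuum.

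Mohler asked whether every weakly chainable, atriodic, tree-like continuum is chainable (see \cite{Lewis}). Oversteegen and Tymchatyn \cite{OT} showed that continua of span zero are weakly chainable, and Hoehn \cite{Hoehn} answered Mohler's question negatively by constructing a non-chainable continuum of span zero. The hereditarily indecomposable case remained open. The best result we know of in that case is due to Hoehn and Oversteegen \cite{HO}: a nondegenerate hereditarily indecomposable continuum of span zero is a pseudo-arc. This is the key step in their classification of the homogeneous plane continua. At the end of their paper they ask whether span zero can be weakened to weak chainability. We show that it can.

\begin{maintheorem}
Every nondegenerate, weakly chainable, hereditarily indecomposable continuum is homeomorphic to the pseudo-arc.
\end{maintheorem}

The plan of the proof has a parallel in Brian's work on the shift map of $\omega^*$ \cite{Brian}. Brian describes a neighborhood of a homeomorphism by a finite digraph that records which cells of a partition hit which others. He then converts a walk through a transitive digraph into a conjugate of the shift. As a result, these conjugates are dense among the chain transitive maps.

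We prove a density theorem of the same kind for a hereditarily indecomposable tree-like continuum $X$: the graphs of maps $X \to \R^n$ are dense among the subcontinua of $X \times \R^n$ that project onto $X$. Our hitting graphs have partial approximations as their vertices. Hereditary indecomposability is what allows a walk in such a graph to be converted into a single map. The closest earlier statement is the theorem of \cite{HO} on lifting maps into neighborhoods of separators of $G \times [0,1]$, where $G$ is a graph. The sets that we approximate need not separate anything, and we use no results from \cite{HO}.

Section~\ref{sec:background} collects some classical facts about subcontinua. Section~\ref{sec:hit} defines the hitting graphs and shows how to realize their walks. Section~\ref{sec:main} proves the approximation theorem and the main theorem, and ends with some consequences. One of these concerns model theory: we extend the theorem of Eagle, Goldbring, and Vignati \cite{EGV} that the pseudo-arc is co-existentially closed, and we show that the theory of continua has a model companion.

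\section{The space $\K(X)$ when $X$ is hereditarily indecomposable}\label{sec:background}

For a continuum $X$, let $\K(X)$ denote the compact space of its subcontinua, with the Hausdorff metric. If $U \sub X$ is open, then $\{A : A \sub U\}$ and $\{A : A \cap U \neq \emptyset\}$ are open in $\K(X)$. Whenever $A \subsetneq B$ are subcontinua, there is an \emph{order arc} from $A$ to $B$, that is, an arc in $\K(X)$ with these endpoints that is linearly ordered by inclusion. If $X$ is nondegenerate, then it has a \emph{Whitney map}. This is a map $\mu : \K(X) \to [0,1]$ that vanishes on singletons, has $\mu(X) = 1$, and satisfies $\mu(A) < \mu(B)$ whenever $A \subsetneq B$. See \cite{IN} for these facts. We also need the cut wire theorem (see \cite{Nadler}).

\begin{lemma}\label{lem:wire}
Let $F_0$ and $F_1$ be closed subsets of a compact Hausdorff space $K$. If no component of $K$ meets both, then $K$ is the union of disjoint closed sets $K_0 \supseteq F_0$ and $K_1 \supseteq F_1$.
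\end{lemma}

A surjective map $\varphi : Z \to X$ between continua is \emph{confluent} if, for every $A \in \K(X)$, each component of $\varphi^{-1}[A]$ is mapped onto $A$. The next lemma is due to Cook \cite{Cook}.

\begin{lemma}\label{lem:cook}
Every map from a continuum onto a hereditarily indecomposable continuum is confluent.
\end{lemma}
\begin{proof}
Let $\varphi : Z \to X$ be such a map, let $A \in \K(X)$, and let $B$ be a component of $\varphi^{-1}[A]$. We may assume $B \neq Z$. An order arc provides a decreasing sequence of continua $B_i \supsetneq B$ with intersection $B$. Each $\varphi[B_i]$ meets $A$ and is not contained in $A$, so it contains $A$. By compactness, $A \sub \bigcap_i \varphi[B_i] = \varphi[B]$.
\end{proof}

A continuum is \emph{tree-like} if it has finite open covers of arbitrarily small mesh whose nerves are trees. Chainable continua are tree-like, subcontinua of tree-like continua are tree-like, and tree-like continua have dimension at most $1$.

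\begin{theorem}[McLean \cite{McLean}]\label{thm:mclean}
Every confluent image of a tree-like continuum is tree-like.
\end{theorem}

The subcontinua of a given size partition a hereditarily indecomposable continuum. This observation goes back to Kelley \cite{Kelley}.

\begin{lemma}\label{lem:levels}
Let $X$ be a nondegenerate hereditarily indecomposable continuum with a Whitney map $\mu$. For $0 \leq t < 1$, let $Y_t = \mu^{-1}(t)$.
\begin{enumerate}
\item Each $x \in X$ lies in exactly one member $p_t(x)$ of $Y_t$, and $p_t : X \to Y_t$ is a continuous open surjection.
\item $Y_t$ is a nondegenerate continuum, and it is tree-like if $X$ is.
\item If $U \sub X$ is nonempty and open, then for all $t$ sufficiently close to $1$, every member of $Y_t$ meets $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
An order arc from $\{x\}$ to $X$ passes through $Y_t$. Two members of $Y_t$ containing $x$ are nested, hence equal. If $x_i \to x$, then every cluster point of the sequence $p_t(x_i)$ belongs to $Y_t$ and contains $x$, so $p_t$ is continuous. It is open because $p_t[U] = \{A \in Y_t : A \cap U \neq \emptyset\}$. This proves (1).

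The fibers of $p_t$ are the members of $Y_t$, which are proper subcontinua of $X$. So $Y_t$ is nondegenerate, and $p_t$ is monotone and therefore confluent. Now (2) follows from Theorem~\ref{thm:mclean}. For (3), note that the subcontinua missing $U$ form a compact set on which $\mu < 1$.
\end{proof}

We end the section with a standard fact about covering spaces.

\begin{lemma}\label{lem:cover}
If a $k$-sheeted covering space of a tree-like continuum $Y$ is connected, with $k$ finite, then $k = 1$.
\end{lemma}
\begin{proof}
Cover $Y$ by finitely many open sets $N_a$, and fix a trivialization of the covering over each $\overline{N_a}$. The transition permutations are locally constant on the compact sets $\overline{N_a} \cap \overline{N_b}$. So there is $\delta > 0$ such that they are constant on subsets of diameter less than $\delta$. Take an open refinement of mesh less than $\delta$ whose nerve is a tree, and give each member the trivialization of some $N_a$ containing it. All transitions are now constant. Moving outward from a root of the tree, we can relabel the sheets so that every transition is the identity. Thus the covering is trivial.
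\end{proof}

\section{The hitting graph of a subcontinuum}\label{sec:hit}

Throughout this section, $X$ is a hereditarily indecomposable continuum and $\Omega$ is an open subset of $X \times \R^n$. The letters $f,g,h$ denote maps $X \to \R^n$. We say that $f$ \emph{passes through} $(x,v)$ if $f(x) = v$. For $S \sub X \times \R^n$ and $A \sub X$, we write $S_A = S \cap (A \times \R^n)$. Let
$$O(f,g) = \big\{x \in X : \big(x,\,(1-s)f(x) + s\,g(x)\big) \in \Omega \text{ for all } s \in [0,1]\big\},$$
and let $O(f) = O(f,f)$. These are open subsets of $X$.

Given $A \in \K(X)$, the \emph{hitting graph} $\Hit(A)$ has as its vertices all maps $f$ with $A \sub O(f)$. Two vertices $f$ and $g$ are adjacent if $A \cap O(f,g) \neq \emptyset$. In particular, vertices that agree at some point of $A$ are adjacent. Each connected component $\mathcal C$ of $\Hit(A)$ determines a \emph{sheet over $A$}, namely the set
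$$\{(x,f(x)) : x \in A \text{ and } f \in \mathcal C\}.$$

If $f$ is a vertex of $\Hit(A)$, then by compactness there are an open $W \supseteq A$ and a $\delta > 0$ such that
$$T = \{(x,v) : x \in W \text{ and } |v - f(x)| < \delta\} \sub \Omega.$$
We call $T$ a \emph{tube around $f$ over $W$}.

\begin{lemma}\label{lem:basic}
Let $A \in \K(X)$.
\begin{enumerate}
\item If $T$ is a tube around $f$ over $W$ and $A \sub W$, then $T_A$ is contained in the sheet over $A$ determined by $f$.
\item The sheets over $A$ determined by different components of $\Hit(A)$ are disjoint, and they are open in $A \times \R^n$.
\item Every finite subgraph of $\Hit(A)$ is a subgraph of $\Hit(A')$ for all $A'$ in some neighborhood of $A$ in $\K(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Through each point of $T_A$ passes a translate $f + w$ with $|w| < \delta$, and this translate is adjacent to $f$. This proves (1), and with it the openness in (2). The sheets are disjoint because vertices that agree at a point of $A$ are adjacent. For (3), the conditions $A' \sub O(f)$ and $A' \cap O(f,g) \neq \emptyset$ are open conditions on $A'$.
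\end{proof}

The next lemma converts a walk into a map. Each step of the walk is taken by means of the cut wire theorem. This use of that theorem is familiar in the study of hereditarily indecomposable continua; compare \cite{KM}.

\begin{lemma}\label{lem:walk}
Let $F \sub W \sub X$, with $F$ closed and $W$ open, and let $f_0,\dots,f_m$ be maps with $W \sub O(f_i)$ for all $i$. Suppose $F$ is a union of subcontinua $A$ such that $f_0,\dots,f_m$ is a walk in $\Hit(A)$. Then there is a map $h$ such that
$$h = f_m \text{ on } F, \qquad h = f_0 \text{ on } X \setminus W, \qquad \text{and} \qquad W \sub O(h).$$
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m = 0$ being trivial. Let $h'$ be the map obtained from $f_0,\dots,f_{m-1}$, and put $O = O(h',f_m)$. Because $h' = f_{m-1}$ on $F$, each of the given subcontinua $A \sub F$ meets $O$.

Suppose a continuum $B$ meets both $F$ and $X \setminus W$. Then $B$ meets one of the given subcontinua $A$ and is not contained in it. By hereditary indecomposability $B \supseteq A$, so $B$ meets $O$. Hence no component of $X \setminus O$ meets both $F$ and $X \setminus W$. By Lemma~\ref{lem:wire}, $X \setminus O$ is the union of disjoint closed sets $K_0$ and $K_1$, where $K_0$ misses $F$ and $K_1 \sub W$.

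The closed sets $K_0 \cup (X \setminus W)$ and $K_1 \cup F$ are disjoint. Choose a map $u : X \to [0,1]$ that equals $0$ on the first and $1$ on the second, and let
$$h = (1-u)\,h' + u\,f_m.$$
Then $h = f_m$ on $F$, and $h = h' = f_0$ on $X \setminus W$. If $x \in O$, then $(x,h(x)) \in \Omega$ by the definition of $O$. If $x \in W \setminus O$, then $h(x)$ is either $h'(x)$ or $f_m(x)$, so again $(x,h(x)) \in \Omega$.
\end{proof}

Now fix, in addition, a continuum $Z \sub \Omega$ that projects onto $X$. Call $A \in \K(X)$ \emph{good} if some vertex of $\Hit(A)$ passes through each point of $Z_A$. Singletons are good, as witnessed by constant maps. If $A$ is good, then the compact set $Z_A$ is covered by the sheets over $A$, which are disjoint and open. So only finitely many of these sheets meet $Z$. Let $k(A)$ denote their number.

The last two lemmas of this section show that $k(A)$ cannot increase when $A$ is perturbed or enlarged.

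\begin{lemma}\label{lem:local}
Suppose $A$ is good, and let $k = k(A)$.
\begin{enumerate}
\item There is an open $W \supseteq A$ such that every subcontinuum of $W$ is good.
\item There are an open neighborhood $\N$ of $A$ in $\K(X)$ and open sets $\Omega^1,\dots,\Omega^k \sub X \times \R^n$ with the following property. For every $A' \in \N$, the set $Z_{A'}$ is covered by the $\Omega^i$, and each $\Omega^i_{A'}$ is contained in a single sheet over $A'$. In particular, $A'$ is good and $k(A') \leq k$.
\end{enumerate}
\end{lemma}
\begin{proof}
By compactness, $Z_A$ is covered by finitely many tubes $T^1,\dots,T^r$, each meeting $Z_A$, where $T^j$ is a tube around a vertex $f_j$ of $\Hit(A)$ over an open set $W_j \supseteq A$. The projection of $Z \setminus \bigcup_j T^j$ to $X$ is compact and misses $A$. Let $W$ be the result of removing this projection from $\bigcap_j W_j$. Then the tubes cover $Z_W$, so (1) follows from Lemma~\ref{lem:basic}(1).

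The maps $f_j$ lie in exactly $k$ components of $\Hit(A)$. Let $\Omega^i$ be the union of the tubes $T^j$ with $f_j$ in the $i$th component. In each of these components, choose a finite connected subgraph containing all the $f_j$ that lie there. By Lemma~\ref{lem:basic}(3), these subgraphs persist in $\Hit(A')$ for all $A'$ in an open neighborhood $\N$ of $A$. We may assume that every member of $\N$ is contained in $W$. Now (2) follows from Lemma~\ref{lem:basic}(1).
\end{proof}

\begin{lemma}\label{lem:monotone}
If $A \sub A'$ are both good, then $k(A') \leq k(A)$.
\end{lemma}
\begin{proof}
We may assume $A \neq A'$. A sheet over $A'$ that meets $Z$ contains a component of $Z_{A'}$. By Lemma~\ref{lem:cook}, this component projects onto $A'$, so it meets $Z_A$. It therefore suffices to show that if $z,z' \in Z_A$ lie in the same sheet over $A$, then they lie in the same sheet over $A'$.

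Choose a vertex $f$ of $\Hit(A')$ passing through $z$, and a vertex $g$ of $\Hit(A)$ passing through $z'$. Then $f$ is also a vertex of $\Hit(A)$, and there is a walk $f = f_0,\dots,f_m = g$ in $\Hit(A)$. Choose an open set $W$, with $A \sub W \sub \bigcap_i O(f_i)$, that omits some point of $A'$. Apply Lemma~\ref{lem:walk} with $F = A$. The resulting map $h$ is a vertex of $\Hit(A')$, since $W \sub O(h)$ and $h = f$ outside $W$. It passes through $z'$, and it agrees with $f$ at a point of $A'$. Hence $z$ and $z'$ lie in the same sheet over $A'$.
\end{proof}

\section{A proof of the main theorem}\label{sec:main}

We keep the notation of Section~\ref{sec:hit}. The goal is to show that if $X$ is tree-like, then all of its subcontinua are good. The first two lemmas allow us to pass from the proper subcontinua of $X$ to $X$ itself.

\begin{lemma}\label{lem:one}
Suppose $X$ is nondegenerate and tree-like, and every proper subcontinuum of $X$ is good. Then there is $t < 1$ such that $k(A) = 1$ for every $A \in Y_t$.
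\end{lemma}
\begin{proof}
Let $k$ be the least value of $k(A)$ among the proper subcontinua $A$. Suppose it is attained at $A_0$, and let $s = \mu(A_0)$. By Lemma~\ref{lem:local} and the continuity of $p_s$, there is a nonempty open $U \sub X$ such that $k(p_s(x)) = k$ for all $x \in U$. By Lemma~\ref{lem:levels}(3), choose $t \in [s,1)$ such that every member of $Y = Y_t$ meets $U$. Each $A \in Y$ then contains $p_s(x)$ for some $x \in U$. By Lemma~\ref{lem:monotone} and the minimality of $k$,
$$k(A) = k \quad \text{for every } A \in Y.$$

It remains to show that $k = 1$. Define $q : Z \to Y$ by $q(x,v) = p_t(x)$. This is a closed surjection with $q^{-1}(A) = Z_A$. Write $z \approx z'$ if $q(z) = q(z')$ and the two points lie in the same sheet over $q(z)$. Let $\widetilde Y$ be the quotient space $Z/{\approx}$. We claim that the map $\widetilde Y \to Y$ induced by $q$ is a $k$-sheeted covering.

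Fix $A \in Y$. Take $\N$ and $\Omega^1,\dots,\Omega^k$ from Lemma~\ref{lem:local}, and let $N = \N \cap Y$. For $A' \in N$, exactly $k$ sheets over $A'$ meet $Z$. The $k$ sets $\Omega^i_{A'}$ cover $Z_{A'}$, and each lies in a single sheet. It follows that they lie in different sheets, and that the sets $Z \cap \Omega^i_{A'}$ are precisely the $\approx$-classes in $Z_{A'}$.

Thus $q^{-1}[N]$ is the disjoint union of the $k$ open, $\approx$-saturated sets $Z^i = q^{-1}[N] \cap \Omega^i$. Each $Z^i$ is also closed in $q^{-1}[N]$. So $q$ restricts to a closed surjection $Z^i \to N$ whose fibers are $\approx$-classes, and the induced map $Z^i/{\approx} \to N$ is a homeomorphism. This proves the claim.

The space $\widetilde Y$ is connected because $Z$ is, and $Y$ is tree-like by Lemma~\ref{lem:levels}(2). Hence $k = 1$ by Lemma~\ref{lem:cover}.
\end{proof}

With only one sheet to consider, any two local approximations to $Z$ are joined by a walk. We can use these walks to glue the approximations together.

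\begin{lemma}\label{lem:glue}
Suppose $X$ is nondegenerate and tree-like, and every proper subcontinuum of $X$ is good. Let $z_1,\dots,z_s \in Z$ and $\e > 0$. Then there is a map $f : X \to \R^n$ whose graph is contained in $\Omega$, contains $z_1$, and comes within $\e$ of every $z_\ell$.
\end{lemma}
\begin{proof}
Fix $t$ as in Lemma~\ref{lem:one}, and write $Y = Y_t$ and $p = p_t$. Say that a map $f$ is \emph{faithful} over $A \in Y$ if it is a vertex of $\Hit(A)$ and the sheet it determines is the one containing $Z_A$. Each $A \in Y$ has a faithful map, and any two maps faithful over $A$ are joined by a walk in $\Hit(A)$.

We first check that the set of members of $Y$ over which $f$ is faithful is open. Suppose $f$ is faithful over $A$, and take $\Omega^1$ from Lemma~\ref{lem:local}. Choose a vertex $g$ of $\Hit(A)$ passing through a point of $Z_A$. The open set $U = \{x : (x,g(x)) \in \Omega^1\}$ meets $A$. If $A' \in Y$ is close enough to $A$, then a fixed walk from $f$ to $g$ persists in $\Hit(A')$, the set $A'$ meets $U$, and $\Omega^1_{A'}$ contains $Z_{A'}$ and lies in a single sheet. So $f$ is faithful over $A'$.

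Next we mark the places where $f$ will be prescribed. Write $z_\ell = (x_\ell,v_\ell)$, and choose a map $g_\ell$ that passes through $z_\ell$ and is faithful over $p(x_\ell)$. The map $p$ is open and $Y$ has no isolated points. So we can choose points $x_\ell'$, with $x_1' = x_1$, such that
\begin{itemize}
\item the continua $A_\ell = p(x_\ell')$ are distinct,
\item $g_\ell$ is faithful over $A_\ell$, and
\item $(x_\ell',g_\ell(x_\ell'))$ is within $\e$ of $z_\ell$.
\end{itemize}
It suffices to find a map $f$ with graph in $\Omega$ such that $f = g_\ell$ on $A_\ell$ for every $\ell$.

Because $Y$ is tree-like, there are an open cover $G_1,\dots,G_r$ of $Y$, no three members of which have a common point, and maps $f_1,\dots,f_r$ such that $f_i$ is faithful over every member of $G_i$. Shrink this cover to a closed cover by sets $C_i \sub G_i$, where $C_i$ contains every $A_\ell$ that belongs to $G_i$. As $\dim Y \leq 1$, there are open sets $V_i$ with
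$$C_i \sub V_i \sub \overline{V_i} \sub G_i \quad \text{and} \quad \dim \partial V_i \leq 0.$$
No $A_\ell$ belongs to any $\partial V_i$. The closed sets $D_j = \overline{V_j} \setminus \bigcup_{i<j} V_i$ cover $Y$. For $i < j$, the set $E_{ij} = D_i \cap D_j$ is contained in $\partial V_i$. Hence the $E_{ij}$ are compact, have dimension at most $0$, and contain no $A_\ell$. They are pairwise disjoint because no three of the $G_i$ meet.

We now form a finite family $\mathcal E$ of pairwise disjoint closed subsets of $Y$. Each $E \in \mathcal E$ is assigned an index $i(E)$, an open set $N_E \supseteq E$, and a sequence of maps, starting at $f_{i(E)}$, that is a walk in $\Hit(A)$ for every $A \in N_E$.
\begin{itemize}
\item Let $i < j$. For each $A \in E_{ij}$ there is a walk from $f_i$ to $f_j$ in $\Hit(A)$, and it persists on a neighborhood of $A$. Since $E_{ij}$ is compact and of dimension at most $0$, it can be partitioned into finitely many closed sets, each inside one of these neighborhoods. Put these sets in $\mathcal E$, with index $i$ and the corresponding neighborhoods and walks.
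\item Each $A_\ell$ belongs to exactly one $D_i$. Put $\{A_\ell\}$ in $\mathcal E$, with index $i$, a walk from $f_i$ to $g_\ell$ in $\Hit(A_\ell)$, and a neighborhood on which this walk persists.
\end{itemize}
After shrinking them, we may assume that the sets $N_E$ are pairwise disjoint.

For each $E \in \mathcal E$, apply Lemma~\ref{lem:walk} to its walk, with $F = p^{-1}[E]$ and $W = p^{-1}[N_E]$. This gives a map $h_E$ that equals the last map of the walk on $p^{-1}[E]$, equals $f_{i(E)}$ outside $p^{-1}[N_E]$, and satisfies $p^{-1}[N_E] \sub O(h_E)$. Define
$$f_i' \,=\, f_i + \sum_{i(E) = i} (h_E - f_i).$$
Then $f_i'$ equals $h_E$ on $p^{-1}[N_E]$ whenever $i(E) = i$, and it equals $f_i$ elsewhere. In particular, $p^{-1}[D_i] \sub O(f_i')$.

If $i < j$, then $f_i' = f_j$ on $p^{-1}[E_{ij}]$. Also $f_j' = f_j$ there, because $E_{ij}$ misses every $N_E$ with $i(E) = j$. So the restrictions of the maps $f_i'$ to the closed sets $p^{-1}[D_i]$ agree on their overlaps. Their union is a map $f : X \to \R^n$ with graph in $\Omega$, and $f = g_\ell$ on $A_\ell$ for every $\ell$.
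\end{proof}

We can now prove the approximation theorem. Give $X \times \R^n$ the maximum of the two coordinate metrics.

\begin{theorem}\label{thm:approx}
Let $X$ be a nondegenerate, hereditarily indecomposable, tree-like continuum, and let $Z \sub X \times \R^n$ be a continuum that projects onto $X$. For every $\e > 0$, there is a map $f : X \to \R^n$ whose graph is at Hausdorff distance less than $\e$ from $Z$.
\end{theorem}
\begin{proof}
Let $\Omega$ be the open $\frac{\e}{3}$-neighborhood of $Z$. We claim that every subcontinuum of $X$ is good.

Suppose not. By Lemma~\ref{lem:local}(1) and compactness, the intersection of a chain of subcontinua that are not good is again not good. By Zorn's lemma, there is a minimal subcontinuum $X'$ that is not good. It is nondegenerate, hereditarily indecomposable, and tree-like. Fix a point $z \in Z_{X'}$ through which no vertex of $\Hit(X')$ passes, and let $Z'$ be the component of $Z_{X'}$ containing $z$. By Lemma~\ref{lem:cook}, $Z'$ projects onto $X'$.

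By minimality, every proper subcontinuum of $X'$ is good, and it remains good when $X,\Omega,Z$ are replaced by $X',\Omega_{X'},Z'$. Lemma~\ref{lem:glue} therefore gives a map $X' \to \R^n$ that passes through $z$ and has its graph in $\Omega$. Any continuous extension of this map to $X$ is a vertex of $\Hit(X')$ passing through $z$. This contradiction proves the claim.

Now apply Lemma~\ref{lem:glue} to $X$ itself, with $\frac{\e}{3}$ in place of $\e$ and with $z_1,\dots,z_s$ an $\frac{\e}{3}$-dense subset of $Z$.
\end{proof}

\begin{theorem}\label{thm:main}
Every nondegenerate, weakly chainable, hereditarily indecomposable continuum is homeomorphic to the pseudo-arc.
\end{theorem}
\begin{proof}
Let $X$ be such a continuum, with metric $d$, and let $\varphi : P \to X$ be a surjective map from a chainable continuum $P$. By Lemma~\ref{lem:cook} and Theorem~\ref{thm:mclean}, $X$ is tree-like. By Bing's theorem, it suffices to show that $X$ is chainable.

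Let $\e > 0$. Since $P$ is chainable and $\varphi$ is uniformly continuous, there is a map $g : P \to \R$ such that $g(a) = g(b)$ implies $d(\varphi(a),\varphi(b)) < \e$. By compactness, there is $\eta \in (0,\e)$ such that
$$|g(a) - g(b)| < 2\eta \quad \Rightarrow \quad d(\varphi(a),\varphi(b)) < \e.$$
The set $Z = \{(\varphi(a),g(a)) : a \in P\}$ is a continuum that projects onto $X$. By Theorem~\ref{thm:approx}, there is a map $f : X \to \R$ whose graph is at Hausdorff distance less than $\eta$ from $Z$.

Suppose $f(x) = f(y)$. Choose $a,b \in P$ such that $(\varphi(a),g(a))$ is within $\eta$ of $(x,f(x))$, and $(\varphi(b),g(b))$ is within $\eta$ of $(y,f(y))$. Then $|g(a) - g(b)| < 2\eta$, and so $d(x,y) < \e + 2\eta < 3\e$. Thus the fibers of $f$ have diameter less than $3\e$, and $X$ is chainable.
\end{proof}

Lelek \cite{Lelek71} asked whether confluent images of chainable continua are chainable. The first part of the next corollary answers this when the domain is hereditarily indecomposable.

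\begin{corollary}
A nondegenerate continuum is a pseudo-arc if either
\begin{enumerate}
\item it is a confluent image of the pseudo-arc, or
\item it is homogeneous, tree-like, and weakly chainable.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, we need only check hereditary indecomposability. In case (1), let $\varphi$ be the confluent map, and suppose that two subcontinua $A$ and $B$ both contain $\varphi(a)$. The components of $a$ in $\varphi^{-1}[A]$ and $\varphi^{-1}[B]$ are nested, so their images $A$ and $B$ are nested. In case (2), use the theorem of Krupski and Prajs \cite{KP} that homogeneous tree-like continua are hereditarily indecomposable.
\end{proof}

We close with an application to model theory. From here on, continua are compact connected Hausdorff spaces and need not be metrizable. The C*-algebras $C(X)$, for $X$ a continuum, are the models of a universal theory $\mathsf{T}$ in continuous logic (see \cite{EGV}). Following Bankston, $X$ is called \emph{co-existentially closed} if $C(X)$ is an existentially closed model of $\mathsf{T}$.

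Embeddings $C(X) \to C(Y)$ correspond to surjections $Y \to X$. The quantifier-free type of a tuple of real-valued functions is given by its range, and convergence of these types is Hausdorff convergence of ranges. So $X$ is co-existentially closed exactly when the following holds:
\begin{itemize}
\item[$(*)$] If $\varphi : Y \to X$ is a surjective map from a continuum, and $a : X \to \R^m$ and $b : Y \to \R^n$ are maps, then the range of $(a \circ \varphi,b)$ is a Hausdorff limit of ranges of maps $(a,f)$ with $f : X \to \R^n$.
\end{itemize}
Bankston \cite{Bankston} proved that co-existentially closed continua are hereditarily indecomposable. Eagle, Goldbring, and Vignati \cite{EGV} proved that the pseudo-arc is co-existentially closed. The next corollary extends their theorem to a class that includes Ingram's non-chainable examples \cite{Ingram}.

\begin{corollary}\label{cor:ec}
A nondegenerate, metrizable, tree-like continuum is co-existentially closed if and only if it is hereditarily indecomposable.
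\end{corollary}
\begin{proof}
One direction is Bankston's theorem. For the other, apply Theorem~\ref{thm:approx} to the range of $(\varphi,b)$, and use the uniform continuity of $a$ to obtain $(*)$.
\end{proof}

It was left open in \cite{EGV} whether $\mathsf{T}$ has a model companion, that is, whether its existentially closed models form an axiomatizable class.

\begin{theorem}\label{thm:companion}
The theory $\mathsf{T}$ has a model companion. It is the complete theory of $C(X)$ for any nondegenerate, metrizable, hereditarily indecomposable, tree-like continuum $X$.
\end{theorem}
\begin{proof}
An elementary substructure of an existentially closed model of $\mathsf{T}$ is existentially closed. So for the first assertion it suffices to prove closure under ultraproducts (see \cite{BBHU}). Let $C(X)$ be the ultraproduct of the algebras $C(X_i)$ along an ultrafilter $\U$, where each $X_i$ satisfies $(*)$. Every family of points $x_i \in X_i$ determines a point of $X$, and such points are dense in $X$.

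Let $\varphi,a,b$ be as in $(*)$, and let $K$ be the range of $(a \circ \varphi,b)$. Represent $a$ by a bounded family of maps $a_i : X_i \to \R^m$. Given $\e > 0$, cover $K$ by open boxes $P_j \times Q_j \sub \R^m \times \R^n$, for $1 \leq j \leq d$, each of which meets $K$ and has diameter less than $\e$. Put
$$B_{ij} = a_i^{-1}\big[\,\overline{P_j}\,\big] \times \overline{Q_j} \qquad \text{and} \qquad Z_i = \textstyle\bigcup_{j} B_{ij} \,\sub\, X_i \times \R^n.$$
Call a subset of $Z_i$ \emph{full} if it projects onto $X_i$ and meets every $B_{ij}$.

Suppose that $Z_i$ has a full component for $\U$-almost all $i$. The image of this component under $(x,v) \mapsto (a_i(x),v)$ is within Hausdorff distance $\e$ of $K$. By $(*)$ for $X_i$, there is a map $f_i$ such that the range of $(a_i,f_i)$ is within $2\e$ of $K$. The family $(f_i)$ represents a map $f$ on $X$, and the range of $(a,f)$ is within $2\e$ of $K$. So it suffices to rule out the opposite case.

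Suppose, then, that for $\U$-almost all $i$ no component of $Z_i$ is full. Fix such an $i$ and a point of $X_i$. The fiber of $Z_i$ over this point is a union of at most $d$ boxes, so at most $d$ components of $Z_i$ meet it. By Lemma~\ref{lem:wire}, each of these components has a clopen neighborhood in $Z_i$ that is not full. The complement of the union of these neighborhoods misses the chosen fiber, so it is not full either. Hence $Z_i$ is the disjoint union of $d+1$ clopen sets $Z_{i0},\dots,Z_{id}$, none of them full. The point is that $d$ does not depend on $i$.

By the Tietze theorem, choose maps $u_{ij\ell} : X_i \to [0,1]$ such that, for $x \in a_i^{-1}[\,\overline{P_j}\,]$, the value $u_{ij\ell}(x)$ is $1$ if $\{x\} \times \overline{Q_j} \sub Z_{i\ell}$ and is $0$ otherwise. Let $u_{j\ell} \in C(X)$ be represented by these maps. By density and continuity:
\begin{itemize}
\item at each point of $a^{-1}[P_j]$, exactly one of $u_{j0},\dots,u_{jd}$ equals $1$, and the others equal $0$;
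\item if $Q_j \cap Q_{j'} \neq \emptyset$, then $u_{j\ell} = u_{j'\ell}$ on $a^{-1}[P_j \cap P_{j'}]$.
\end{itemize}
Given $y \in Y$, choose $j$ with $(a(\varphi(y)),b(y)) \in P_j \times Q_j$, and let $\ell(y)$ be the index $\ell$ for which $u_{j\ell}(\varphi(y)) = 1$. By the two properties above, $\ell(y)$ does not depend on $j$ and is locally constant. As $Y$ is connected, $\ell(y)$ has a single value $\ell$.

The set $Z_{i\ell}$ is not full, so there are two possibilities. First, there may be a $j$ such that $Z_{i\ell}$ misses $B_{ij}$ for $\U$-almost all $i$. Then $u_{j\ell}$ vanishes on $a^{-1}[P_j]$, which is impossible because $P_j \times Q_j$ meets $K$. Second, for $\U$-almost all $i$, the set $Z_{i\ell}$ may miss the fiber over some $x_i \in X_i$. Let $x \in X$ be the point determined by $(x_i)$, and choose $y \in \varphi^{-1}(x)$ and $j$ with $(a(x),b(y)) \in P_j \times Q_j$. Then $u_{ij\ell}(x_i) = 0$ for $\U$-almost all $i$, so $u_{j\ell}(x) = 0$. This contradicts $\ell(y) = \ell$. Hence $X$ satisfies $(*)$, and the model companion exists.

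Any two models $C(X)$ and $C(X')$ of $\mathsf{T}$ embed in $C(X \times X')$, so the model companion is complete. The second assertion now follows from Corollary~\ref{cor:ec}.
\end{proof}

\end{document}
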